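\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The exponent $1/3$ in every dimension]{The Nash--Kuiper theorem up to the exponent $1/3$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Isometric immersions, Monge--Amp\`ere system, very weak Hessian, convex integration.\\ \indent 2020 {\it MSC: 53C42, 53C21, 35J96, 35F50.}}


\begin{abstract}
We study the isometric immersions of a compact orientable Riemannian manifold $(\Sigma,g)$ of dimension $n$ in codimension one, that is, the solutions of
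$$\partial_iu\cdot\partial_ju=g_{ij},\qquad u:\Sigma\to\R^{n+1}.$$
We prove that every short immersion is a uniform limit of solutions of class $C^{1,\alpha}$, for all $\alpha<1/3$ and all $n$. The previous range was $\alpha<1/(2n-1)$. The same result holds for the Monge--Amp\`ere system and for very weak solutions of the $2$-Hessian equation.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{iso}
u^*e=g,\qquad u:\Sigma\to\R^{n+1},
\end{equation}
where $(\Sigma,g)$ is a compact Riemannian manifold of dimension $n\ge2$ and $e$ is the Euclidean metric. We also treat its small slope version, the Monge--Amp\`ere system
\begin{equation}\label{MA}
\nabla v\otimes\nabla v+2\sym\nabla z=H,\qquad v:\Omega\to\R,\quad z:\Omega\to\R^n,\quad\Omega\subset\R^n.
\end{equation}

An immersion is called {\it short} if $u^*e\le g$. Nash \cite{Nash} and Kuiper \cite{Kuiper} proved that short immersions are uniform limits of $C^1$ solutions of \eqref{iso}. On the other hand, Borisov showed that solutions of class $C^{1,\alpha}$ with $\alpha>2/3$ are rigid on spheres of dimension two and positive curvature; see \cite{CDS} for a proof. The problem is then to find the exponents $\alpha$ for which the Nash--Kuiper theorem holds in $C^{1,\alpha}$. The analogy with Onsager's conjecture points to the value $1/3$, while other arguments point to $1/2$; see \cite{DS,Gromov,CHI2,In}.

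The range $\alpha<1/(1+n+n^2)$ was announced by Borisov \cite{Bor} and proved on domains by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. For $n=2$ it was improved to $\alpha<1/5$ in \cite{DIS}, and Cao and Sz\'ekelyhidi \cite{CS} extended both results to compact manifolds. Cao, Hirsch and Inauen \cite{CHI2} obtained $\alpha<1/(1+n^2-n)$. The best range that we know of is $\alpha<1/(2n-1)$, due to Inauen \cite{In}. For \eqref{MA} we refer to \cite{LP,Le,CHI1}. These exponents reach $1/3$ only for surfaces, and they tend to zero as $n\to\infty$.

We prove that there is no loss with the dimension:

\smallskip
{\it For every $n$, the Nash--Kuiper theorem holds in $C^{1,\alpha}$ for all $\alpha<1/3$, on every compact orientable manifold, with or without boundary.}
\smallskip

The precise statement is Theorem \ref{main}. For instance, the unit sphere $S^n$ has $C^{1,\alpha}$ isometric embeddings into arbitrarily small balls of $\R^{n+1}$ for all $\alpha<1/3$.

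Our result on the $2$-Hessian equation uses the divergence form of the Hessian determinant,
\begin{equation}\label{det}
\det D^2v=(v_{x_1}v_{x_2})_{x_1x_2}-\tfrac12(v_{x_2}^2)_{x_1x_1}-\tfrac12(v_{x_1}^2)_{x_2x_2}.
\end{equation}
This identity is classical in compensated compactness \cite{CLMS}. It is the basis of the work of Escudero and Peral \cite{EP} on epitaxial growth, where it gives a Lagrangian and where differences of determinants are estimated by moving one derivative from one factor to another. Formula \eqref{det} says that the determinant only sees $dv\otimes dv$ modulo symmetric gradients, which is the known link with \eqref{MA}; see \cite{LP}.

In the main proof we apply an integration by parts to the square $\omega\otimes\omega$ of a one-form which need not be closed. Modulo symmetric gradients, a change of $\omega$ then acts as a change of $v$ does, but it does not bend the hypersurface. Hence a rank one part of the metric defect can be used as a second unknown. The unknown $v$ takes care of one direction, a second direction carries $\omega$, and $\omega$ takes care of the remaining $n-2$ directions by induction. The two processes produce errors for each other, and we close the estimates by correcting these errors after a long delay. Afterwards the first two directions exchange their roles.

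Several tools come from earlier work. The corrugations are Kuiper's, in the form used in \cite{LP}, and their localization goes back to Nash. The repeated integration by parts of oscillating errors is due to Cao, Hirsch and Inauen \cite{CHI2}. The mollification scheme is that of \cite{CDS}. Different unknowns are assigned to different directions in the constructions in higher codimension \cite{Le,CHIL}. A general passage from \eqref{MA} to \eqref{iso} was given by Inauen and Lewicka \cite{IL}; we argue directly in our case.

Section \ref{prel} contains the algebraic identities and a calculus of estimates in moving frames. In Section \ref{model} we prove the main estimate for a model problem, by induction on the number of directions. The existence theorems are deduced in Section \ref{exist}, and Section \ref{final} contains some comments and questions.

\section{Preliminaries. Identities and frames}\label{prel}

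In this section and the next one all fields are smooth and defined on $\R^d$, and $\nabla$ is the Euclidean derivative. For one-forms we write $\omega^2=\omega\otimes\omega$, $\omega\odot\tau=\sym(\omega\otimes\tau)$ and $\E U=2\sym\nabla U$. Given a symmetric $2$-tensor $h$, a function $w$ and a one-form $U$, we put
$$Q_h(w,U)=\E U+(dw)^2-2wh.$$
This is the leading change in the metric of a hypersurface with second fundamental form $h$, under a normal displacement $w$ and a tangential displacement $U$. We have $Q_{bh}(bw,b^2U)=b^2Q_h(w,U)$ for constant $b$. From $\E(w\omega)=2\,dw\odot\omega+2w\sym\nabla\omega$ we get the two basic identities
\begin{align}
Q_{\sym\nabla\omega}(w,U)&=(\omega+dw)^2-\omega^2+\E(U-w\omega),\label{host}\\
Q_h(w,U)+Q_{h+\nabla^2w}(w',U')&=Q_h(w+w',\,U+U'-w'dw).\label{comp}
\end{align}
In \eqref{host} the one-form $\omega$ is arbitrary.

All objects may depend on a large real parameter $K$ and on a further index, which we do not write. Implied constants are independent of both. Every assertion is made for $K$ larger than a threshold which depends only on the constants in its hypotheses.

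\begin{definition}
Let $X=(X_1,\dots,X_d)$ be a frame on $\R^d$, with dual coframe $(\theta_1,\dots,\theta_d)$, and let $a>0$. A function $f$ is $O_X(a)$ if for every $m\ge0$ there is $C_m$ such that
$$\sup|X_{i_1}\cdots X_{i_m}f|\le C_ma\quad\text{for all }i_1,\dots,i_m.$$
A covariant tensor is $O_X(a)$ if its components in the frame $X$ are $O_X(a)$.

If $V$ is spanned by some of the $X_i$, an identity or an estimate holds {\it on $V$} if it holds for the components along these vectors. Derivatives are still taken along all the vectors of the frame.

The frame is {\it admissible} if $\nabla\theta_i=O_X(1)$ for all $i$. A frame $Y$ {\it refines} $X$ if $Y_j=\sum_ic_{ij}X_i$ with $c_{ij}=O_Y(1)$.
\end{definition}

\begin{lemma}\label{calc}
\begin{itemize}
\item[a)] If $X$ is admissible and $T=O_X(a)$, then $\nabla T=O_X(a)$.
\item[b)] If $Y$ refines $X$, then $T=O_X(a)$ implies $T=O_Y(a)$. The same holds on a subbundle which is spanned by a part of each frame. Refinement is transitive, and $c_{ij}=O_X(1)$ suffices in its definition.
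\item[c)] Let $Y_i=K^{-a_i}X_i$ with constants $a_i\ge0$. If $\nabla\theta_i=O_X(\kappa)$ for all $i$, then the derivatives of the coframe of $Y$ are $O_Y(\kappa K^{\max a_i-2\min a_i})$.
\item[d)] Let $\theta_i'=\theta_i+O_X(s)$, where $s\to0$ as $K\to\infty$. Then $\theta'$ is the coframe of a frame $X'_j=X_j+\sum_iO_X(s)X_i$, and each of $X,X'$ refines the other. If $\nabla\theta_i=O_X(\kappa)$ for all $i$, with $\kappa\le1$, then $\nabla\theta_i'=O_{X'}(\kappa+s)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is the Leibniz rule. For b), induction shows that $Y_{j_1}\cdots Y_{j_m}f$ is a finite sum of $X$-derivatives of $f$ with coefficients $O_Y(1)$. If $c_{ij}=O_X(1)$, then each $Y_j$ preserves the class $O_X(1)$, and so $c_{ij}=O_Y(1)$. In c) the component $(\nabla\theta_i)(X_j,X_l)$ is multiplied by $K^{a_i-a_j-a_l}$. For d), invert a matrix of the form $I+O_X(s)$ and use a) and b).
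\end{proof}

Admissible frames need not come from coordinates, so we have to localize. For $p\in\R^d$ let $t=t^p$ be the affine coordinates given by $x=p+\sum t_iX_i(p)$.

\begin{lemma}\label{cover}
Let $X$ be admissible and let $r>0$ be a small constant. There is a cover of $\R^d$ by sets $\mathcal B_p=\{|t^p|<r\}$, each of which meets a bounded number of the others, and there are functions $\chi_p=O_X(1)$, supported in $\mathcal B_p$, with $\sum\chi_p^2=1$. On $\mathcal B_p$ we have $dt_i=O_X(1)$ and $|X_jt_i-\delta_{ij}|\le Cr$, with $C$ independent of $r$. All these bounds are uniform in $p$.
\end{lemma}

\begin{proof}
Write $\theta_i=\sum_jM_{ij}dt_j$. Then $M(0)=I$ and
$$\partial_{t_l}M_{ij}=\sum_{a,b}(\nabla\theta_i)(X_a,X_b)M_{al}M_{bj}.$$
Hence $|M-I|\le C|t|\le1/10$ on a fixed ball $|t|\le r_0$. Differentiating the equation, we find that all derivatives of $M$ are bounded there. In particular the metric $\sum\theta_i^2$ is uniformly comparable with $|dt|^2$ on that ball.

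For $r\le r_0/100$, take as centers a maximal $r/8$-separated set for this metric. The sets $\{|t^p|<r/4\}$ cover $\R^d$, and a comparison of volumes bounds the number of neighbors of $\mathcal B_p$. Finally, let $\chi$ be a bump function supported in $|t|<r$ and equal to $1$ for $|t|\le r/4$, and set $\chi_p=\chi(t^p)/(\sum_{p'}\chi(t^{p'})^2)^{1/2}$.
\end{proof}

\section{The model problem: induction on the number of directions}\label{model}

We want to reproduce a given tensor by $Q_h(w,U)$, with an error of about the size of $1/\|\nabla^2w\|_\infty$. For the induction we need to do this along a subbundle, with the other directions acting as parameters. From now on $\ep\in(0,1)$ and
$$\beta=K^{-4+\ep}.$$

\begin{definition}\label{Pk}
Let $0\le k\le d$. Property $(P_k)$ holds if for every $\ep$ there are numbers $\rho_1,\dots,\rho_k\in(0,K]$, depending only on $k,\ep,K$, such that the following is true. Let $X$ be an admissible frame, $V=\operatorname{span}(X_1,\dots,X_k)$, and
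$$X_i'=K^{-3}X_i\quad(i\le k),\qquad X_i'=K^{-2}X_i\quad(i>k).$$
If the symmetric tensors $h,F$ are $O_X(1)$ on $V$, then there are $w,U=O_{X'}(K)$ such that
$$\sum_{i\le k}\rho_i\theta_i^2+F-Q_h(w,U)=O_{X'}(\beta^2),\qquad h+\nabla^2w=O_{X'}(\beta)\qquad\text{on }V.$$
\end{definition}

In the original frame the error is $O(K^{-2+2\ep})$ and the Hessian is $O(K^{2+\ep})$. Property $(P_0)$ is trivial. We shall prove $(P_1)$, and then that $(P_{k-2})$ implies $(P_k)$.

\subsection{Corrugations in one direction}

The first lemma removes one row of a tensor, to second order.

\begin{lemma}\label{row}
Let $X$ be admissible, $F=O_X(K^{-\ep})$ and $h=O_X(K^2)$. Put $Y=K^{-2}X$. Then there are $w=O_Y(K^{-2})$ and $U=O_Y(K^{-4})$ such that $T=\theta_1^2+F-Q_h(w,U)$ satisfies
$$T=O_Y(K^{-4}),\qquad T(Y_1,\cdot)=O_Y(K^{-8}).$$
Moreover $h+\nabla^2w=O_Y(K^{-2})$.
\end{lemma}

\begin{proof}
Write $\lambda=K^2$ and take the cover of Lemma \ref{cover}. On $\mathcal B_p$ consider the linear functions
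$$\ell_{p,1}=t_1-\sum_{i\ge2}t_i,\qquad\ell_{p,i}=t_1+t_i\quad(2\le i\le d).$$
They are independent and their mean is $t_1$. If $r$ is small and $K$ is large, then $|X_1\ell_{p,i}-1|\le1/4$, and we can write
$$\theta_1+F(X_1,\cdot)=\sum_ic_{p,i}\,(X_1\ell_{p,i})\,d\ell_{p,i}\quad\text{on }\mathcal B_p,\qquad c_{p,i}\ge\frac1{2d},\quad c_{p,i}=O_X(1).$$
For $\iota=(p,i)$ put $a_\iota=\chi_p\sqrt{c_{p,i}}=O_X(1)$. Then
\begin{equation}\label{mean}
\Big(\theta_1^2+F-\sum_\iota a_\iota^2(d\ell_\iota)^2\Big)(X_1,\cdot)=0.
\end{equation}
Since the number of neighbors is bounded, we can choose $m_\iota$ in a fixed finite subset of $\{1,3,9,\dots\}$ so that $m_\iota\ne m_{\iota'}$ whenever $\iota\ne\iota'$ and the corresponding sets meet. Define
$$w=\sum_\iota\frac{\sqrt2\,a_\iota}{\lambda m_\iota}\sin(\lambda m_\iota\ell_\iota).$$
Expanding the products, we obtain
\begin{equation}\label{expand}
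(dw)^2-2wh=\sum_\iota a_\iota^2(d\ell_\iota)^2+\lambda^{-2}\sum_\iota m_\iota^{-2}(da_\iota)^2+\operatorname{Re}\sum_\Phi T_\Phi e^{\mathrm i\lambda\Phi}.
\end{equation}
Here $T_\Phi=O_X(1)$, and the supports of these tensors have bounded overlap. The phase $\Phi$ is $m_\iota\ell_\iota$, $2m_\iota\ell_\iota$, or $m_\iota\ell_\iota\pm m_{\iota'}\ell_{\iota'}$ with $\iota\neq\iota'$. In all cases $d\Phi=O_X(1)$ and $|X_1\Phi|\ge3/4$ near the support of $T_\Phi$.

Because of this lower bound, the equation $2\mathrm i(\eta\odot d\Phi)(X_1,\cdot)=T_\Phi(X_1,\cdot)$ has a unique solution $\eta=O_X(1)$, supported in the support of $T_\Phi$. Then
$$T_\Phi e^{\mathrm i\lambda\Phi}-\E\big(\lambda^{-1}\eta\,e^{\mathrm i\lambda\Phi}\big)=\big(T_\Phi-2\mathrm i\,\eta\odot d\Phi\big)e^{\mathrm i\lambda\Phi}-\lambda^{-1}(\E\eta)e^{\mathrm i\lambda\Phi},$$
and the first term on the right has zero first row. We repeat the operation with $-\E\eta=O_X(1)$ in place of $T_\Phi$, obtaining a one-form $\eta'$, and we set
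$$U=-\operatorname{Re}\sum_\Phi(\lambda^{-1}\eta+\lambda^{-2}\eta')e^{\mathrm i\lambda\Phi}.$$
By \eqref{mean} and \eqref{expand}, the components of $T$ in the frame $X$ are $O_Y(1)$, and those in the first row are $O_Y(\lambda^{-2})$. These are the stated bounds. The last assertion follows since $Y$ is admissible.
\end{proof}

\begin{corollary}\label{P1}
Property $(P_1)$ holds.
\end{corollary}

\begin{proof}
Replace by zero the components of $h$ and $F$ outside $V$. Apply the lemma to $K^{-\ep}F$ and $K^{-\ep/2}h$, and multiply $w$ by $K^{\ep/2}$ and $U$ by $K^\ep$. Then $\rho_1=K^\ep$. Since $X_1'=K^{-1}Y_1$, on $V$ the error is $O_{X'}(K^{-10+\ep})$ and $h+\nabla^2w=O_{X'}(K^{-4+\ep/2})$.
\end{proof}

\subsection{A rank one tensor as a second unknown}

For the rest of this section we fix $k\ge2$ and $\ep$, and we assume $(P_{k-2})$. We denote by $\rho_3,\dots,\rho_k$ the numbers that it provides. For a frame $X$ we write
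$$V=\operatorname{span}(X_1,\dots,X_k),\quad W=\operatorname{span}(X_2,\dots,X_k),\quad Z=\operatorname{span}(X_3,\dots,X_k).$$
Put $A=K^{28}$. We call $X$ {\it adapted} if
\begin{equation}\label{adapted}
\nabla\theta_i=O_X(K^{-14})\ \text{ for all }i,\qquad\sym\nabla(A\theta_2)=O_X(1)\ \text{ on }Z.
\end{equation}
Let $X^*$ be the frame with coframe
\begin{equation}\label{star}
\theta_2^*=\beta^{-1}\theta_2,\qquad\theta_i^*=K^3\theta_i\quad(3\le i\le k),\qquad\theta_i^*=K^2\theta_i\quad(i=1\text{ or }i>k).
\end{equation}

The next lemma reduces the error on $W$ by tilting $\theta_2$. It does not use $w$.

\begin{lemma}\label{free}
Let $X$ be adapted and $F=O_X(1)$. There is an adapted frame $X^+$ with
\begin{equation}\label{tilt}
\theta_2^+=\theta_2^*+\sum_{i=2}^kO_{X^*}(K^{-23})\,\theta_i^*,\qquad\theta_i^+=\theta_i^*\quad(i\ne2),
\end{equation}
and there is $U=O_{X^+}(A)$, such that
$$(A\theta_2)^2+\sum_{i=3}^k\rho_i\theta_i^2+F-\E U=(A\beta\,\theta_2^+)^2+F^+,$$
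where $F^+=O_{X^+}(A)$, and $F^+=O_{X^+}(\beta^2)$ on $W$.
\end{lemma}

\begin{proof}
Put $\omega=A\theta_2$. We apply $(P_{k-2})$ to the subbundle $Z$, with the tensors $\sym\nabla\omega$ and $F$, and we call $S,U'$ the resulting function and one-form. The frame $X^*$ refines the frame $X'$ of that property. Therefore, writing $O$ for $O_{X^*}$, we have $S,U'=O(K)$ and
\begin{equation}\label{onZ}
T=O(\beta^2),\qquad\sym\nabla\omega+\nabla^2S=O(\beta)\qquad\text{on }Z,
\end{equation}
where $T=\sum_{i=3}^k\rho_i\theta_i^2+F-Q_{\sym\nabla\omega}(S,U')$.

By Lemma \ref{calc} c), $\nabla\theta_i^*=O(K^{-14})$. Moreover $\omega=A\beta\theta_2^*=O(K^{25})$ and $\nabla\omega=O(K^{14})$. It follows that $T=O(K^{15})$ in all components, and that $U=U'-S\omega=O(K^{26})$. By \eqref{host},
$$\omega^2+\sum_{i=3}^k\rho_i\theta_i^2+F-\E U=(\omega+dS)^2+T.$$
With components taken in the frame $X^*$, define
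$$\sigma=\sum_{i=2}^k(X_i^*S)\,\theta_i^*=O(K),\qquad\tau=\frac1{A\beta}\Big(\frac12T_{22}\theta_2^*+\sum_{i=3}^kT_{2i}\theta_i^*\Big)=O(K^{-9}).$$
Put $\omega^+=\omega+\sigma+\tau$ and $\theta_2^+=\omega^+/(A\beta)$. Then \eqref{tilt} holds, and $X^+$ and $X^*$ refine each other. The tensor $F^+=(\omega+dS)^2+T-(\omega^+)^2$ is $O(K^{26})$.

On $W$ we have $dS=\sigma$, and so
$$F^+=(T-2\,\omega\odot\tau)-2\,\sigma\odot\tau-\tau^2\qquad\text{on }W.$$
The first term has zero second row on $W$, by the choice of $\tau$, and it equals $T$ on $Z$. The other two are $O(K^{-8})$. Hence $F^+=O(\beta^2)$ on $W$.

It remains to see that $X^+$ is adapted. The first condition in \eqref{adapted} follows from Lemma \ref{calc} d). For the second, observe that on $Z$
$$\sym\nabla\sigma=\nabla^2S-\sum_{i=1\text{ or }i>k}(X_i^*S)\sym\nabla\theta_i^*=\nabla^2S+O(K^{-13}).$$
Since $\nabla\tau=O(K^{-9})$, \eqref{onZ} gives $\sym\nabla\omega^+=O(\beta)$ on $Z$. All components of $\nabla\omega^+$ are $O(K^{14})$, so passing from $X_i^*$ to $X_i^+$ changes them by $O(K^{-9})$. We divide by $\beta$ to conclude.
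\end{proof}

\subsection{Coupling the two constructions}

Lemma \ref{free} leaves large errors in the first row, and Lemma \ref{row} leaves large errors on $W$. We apply the second of them with a much higher frequency in the first direction. It can then correct the first row with a very small amplitude, and its own errors can wait for $L$ steps.

Fix an integer $L\ge36/\ep$, so that
\begin{equation}\label{L}
AK^{-\ep L}\le K^{-8}.
\end{equation}

\begin{lemma}\label{phase}
For each integer $J>L$ there are numbers $r_2,\dots,r_k\in(0,K^{4L}]$ and $\gamma\in(0,\beta^J]$, depending only on $k,\ep,L,J,K$, with the following property. Let $X$ be admissible, and let $h=O_X(1)$ and $F=O_X(K^{-1})$ on $V$. Then there are an admissible frame $\tilde X$ and $w,U=O_{\tilde X}(1)$ such that, on $V$,
$$\theta_1^2+\sum_{i=2}^kr_i\theta_i^2+F-Q_h(w,U)=\gamma^2\big(\tilde\theta_2^2+O_{\tilde X}(K^{-1})\big),\qquad h+\nabla^2w=O_{\tilde X}(\gamma).$$
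The frame $\tilde X$ refines $X$, and its coframe satisfies
\begin{equation}\label{newframe}
\begin{gathered}
\tilde\theta_i=K^{5L+2J}\theta_i\quad(i=1\text{ or }i>k),\qquad\tilde\theta_i=K^{5L+3J}\theta_i\quad(3\le i\le k),\\
\tilde\theta_2=\sum_{i=2}^kO_{\tilde X}(K^{5L+4J})\,\theta_i.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1.- Amplitudes.} Put
$$b_j=b_0\beta^j,\qquad B_j=K^{L-\ep L/2}\,b_j,\qquad\text{where}\quad\sum_{j<J}b_j^2K^{10L+4j}=1.$$
Then $\frac12K^{-5L}\le b_0\le K^{-5L}$ and $B_0\le K^{-4L}$. Define
$$r_2=A^2B_0^2K^{10L},\qquad r_i=\rho_i\sum_{j<J}B_j^2K^{10L+6j}\quad(i\ge3),\qquad\gamma=AB_J.$$
Since $L\ge36$ and $\beta^2K^6\to0$, these numbers obey the stated bounds.

\smallskip
{\it Step 2.- Frames.} Let $Y^0_i=K^{-5L}X_i$ for $2\le i\le k$, and $Y^0_i=K^{-3L}X_i$ otherwise. The derivatives of its coframe are $O_{Y^0}(K^{-L})$, so $Y^0$ is adapted. In Step 4 we shall obtain $Y^{j+1}$ from $Y^j$ by Lemma \ref{free}. We denote by $\theta_{j,i}$ the coframe of $Y^j$, and we put $\omega_j=AB_j\theta_{j,2}$.

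Let $\hat Y^j$ be obtained from $Y^j$ by multiplying by $K^{-2L}$ the vectors with $i=1$ or $i>k$. By \eqref{star}, \eqref{tilt} and Lemma \ref{calc}, the following facts hold.
\begin{itemize}
\item[i)] Every $\hat Y^j$ is admissible. Indeed $\hat Y^0=K^{-5L}X$, and $\hat Y^{j+1}$ comes from $\hat Y^j$ by a rescaling with exponents in $[2,4]$ followed by a small perturbation.
\item[ii)] $\hat Y^{j+1}$ refines $K^{-2}\hat Y^j$.
\item[iii)] The subbundle $W$ does not depend on $j$, and the vectors with $i=1$ or $i>k$ are multiplied by $K^{-2}$ at each step. On $W$, the matrix which expresses $Y^{j+1}$ in terms of $Y^j$ is $O_{Y^{j+1}}(K^{-3})$, and its inverse is $O_{Y^{j+1}}(K^4)$.
\end{itemize}
From now on all symmetric tensors are restricted to $V$. When we apply one of the lemmas, we give them zero components in the directions $i>k$. Such a tensor is in a unique way the sum of a {\it row part}, which vanishes on $W\times W$, and a {\it $W$-part}, which vanishes when one argument is $X_1$. By iii), this splitting is the same for all our frames.

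\smallskip
{\it Step 3.- The delay.} Let $P_l=O_{\hat Y^{l+1}}(b_l^2)$ be a $W$-part, and let $0\le m\le L$. By iii), $P_l=O_{\hat Y^{l+1+m}}(K^{-6m}b_l^2)$. Moreover
$$K^{-6m}b_l^2\le K^{(2-2\ep)m+8-(2-\ep)L}B_{l+1+m}^2\le K^{8-\ep L}B_{l+1+m}^2\le B_{l+1+m}^2.$$
For $m=L$ we may drop the hat, because $Y^{l+1+L}$ and $\hat Y^{l+1}$ have the same vectors outside $W$. Thus
\begin{equation}\label{delay}
P_l=O_{\hat Y^{l+1+m}}(B_{l+1+m}^2)\quad(0\le m\le L),\qquad P_l=O_{Y^{l+1+L}}(B_{l+1+L}^2).
\end{equation}

\smallskip
{\it Step 4.- The iteration.} Put
$$R_j=b_j^2K^{10L+4j}\theta_1^2+B_j^2K^{10L+6j}\sum_{i=3}^k\rho_i\theta_i^2.$$
For $0\le j\le J$ we construct $w_j,U_j=O_{\hat Y^j}(1)$ such that
\begin{equation}\label{inv}
\omega_0^2+\sum_{l<j}R_l+F-Q_h(w_j,U_j)=\omega_j^2+F_j+G_j+\sum_{l=\max(0,j-L)}^{j-1}P_l.
\end{equation}
Here the $P_l$ are as in Step 3, $F_j$ is a $W$-part, $G_j$ is a row part, and
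\begin{equation}\label{invb}
F_j=O_{Y^j}(B_j^2),\qquad G_j=O_{\hat Y^j}(K^{-\ep}b_j^2),\qquad h+\nabla^2w_j=O_{\hat Y^j}(K^2b_j).
\end{equation}
For $j=0$ take $w_0=0$ and $U_0=0$, and split $F=F_0+G_0$. Then \eqref{invb} holds because $b_0\ge\frac12K^{-5L}$.

Suppose that $j<J$ has been reached. We apply Lemma \ref{row} in the frame $\hat Y^j$ to $b_j^{-2}G_j$ and $b_j^{-1}(h+\nabla^2w_j)$, and we scale back. We apply Lemma \ref{free} in the frame $Y^j$ to $B_j^{-2}F_j$, and we scale back as well. This gives $Y^{j+1}$ and $w',U',U''$, with
\begin{align*}
b_j^2K^{10L+4j}\theta_1^2+G_j-Q_{h+\nabla^2w_j}(w',U')&=P_j+G',\\
\omega_j^2+B_j^2K^{10L+6j}\sum_{i=3}^k\rho_i\theta_i^2+F_j-\E U''&=\omega_{j+1}^2+F'+G''.
\end{align*}
The tensors $P_j,F'$ are $W$-parts and $G',G''$ are row parts. By the two lemmas and ii),
\begin{gather*}
P_j=O_{\hat Y^{j+1}}(b_j^2),\qquad G'=O_{\hat Y^{j+1}}(K^{-8}b_j^2),\\
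F'=O_{Y^{j+1}}(B_{j+1}^2),\qquad G''=O_{Y^{j+1}}(AB_j^2).
\end{gather*}
Each component of a row part gains at least a factor $K^{-2L}$ when we pass from $Y^{j+1}$ to $\hat Y^{j+1}$. Since $K^{-2L}B_j^2=K^{-\ep L}b_j^2$, \eqref{L} gives $G''=O_{\hat Y^{j+1}}(K^{-8}b_j^2)$. We set
\begin{gather*}
w_{j+1}=w_j+w',\qquad U_{j+1}=U_j+U'+U''-w'dw_j,\\
G_{j+1}=G'+G'',\qquad F_{j+1}=F'+P_{j-L},
\end{gather*}
with $P_{j-L}=0$ if $j<L$.

By \eqref{comp}, identity \eqref{inv} holds for $j+1$. The bound on $F_{j+1}$ follows from \eqref{delay}, and the bound on $G_{j+1}$ from $K^{-8}b_j^2=K^{-2\ep}b_{j+1}^2$. Lemma \ref{row} also gives $h+\nabla^2w_{j+1}=O_{\hat Y^{j+1}}(K^{-2}b_j)$, and $K^{-2}b_j\le K^2b_{j+1}$. Finally $w_{j+1},U_{j+1}=O_{\hat Y^{j+1}}(1)$, because $b_j\le1$ and $AB_j^2\le1$.

\smallskip
{\it Step 5.- Conclusion.} Take $\tilde X=\hat Y^J$, $w=w_J$ and $U=U_J$. By Step 1,
$$\omega_0^2+\sum_{l<J}R_l=\theta_1^2+\sum_{i=2}^kr_i\theta_i^2,\qquad\omega_J=\gamma\tilde\theta_2.$$
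By \eqref{delay} and \eqref{invb}, the remaining terms on the right of \eqref{inv} are $O_{\tilde X}(B_J^2)$, and $B_J^2=A^{-2}\gamma^2$. Also $K^2b_J\le\gamma$. The relations \eqref{newframe} follow from \eqref{star}, \eqref{tilt} and iii).
\end{proof}

\subsection{The main estimate}

The form $\tilde\theta_2$ now holds almost all the remaining defect. We make it the first direction and start again.

\begin{proposition}\label{allk}
Property $(P_k)$ holds for all $0\le k\le d$.
\end{proposition}

\begin{proof}
By Corollary \ref{P1}, it is enough to deduce $(P_k)$ from $(P_{k-2})$. We keep the notation above, and for a coframe $\theta$ we write $\mathcal R(\theta)=\theta_1^2+\sum_{i=2}^kr_i\theta_i^2$.

\smallskip
{\it Step 1.- Exchange of two directions.} Let $X,h,F$ be as in Lemma \ref{phase}, and put
$$R'=\gamma^2\Big(r_2K^{10L+4J}\theta_1^2+K^{10L+6J}\sum_{i=3}^kr_i\theta_i^2\Big).$$
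Its coefficients are at most $K^{14L-2(1-\ep)J}$, which is less than $K^{-1}$ if $J$ is large. We apply Lemma \ref{phase} to $F-R'$, and we let $X^\sharp$ be the frame $\tilde X$ with its first two vectors exchanged. By \eqref{newframe}, $\gamma^2\tilde\theta_2^2+R'=\gamma^2\mathcal R(\theta^\sharp)$. Hence, on $V$,
$$\mathcal R(\theta)+F-Q_h(w,U)=\gamma^2\big(\mathcal R(\theta^\sharp)+F^\sharp\big),\qquad h+\nabla^2w=\gamma h^\sharp,$$
with $F^\sharp=O_{X^\sharp}(K^{-1})$ and $h^\sharp=O_{X^\sharp}(1)$. These are again the hypotheses of the lemma.

We iterate $M$ times, using \eqref{comp} and homogeneity, and we obtain frames $X^{(1)},\dots,X^{(M)}$. If we only assume $h,F=O_X(1)$ on $V$, we apply this to $K^{-1}h$ and $K^{-2}F$ and scale back. The result is a pair $w,U=O_{X^{(M)}}(K^2)$ such that, on $V$,
\begin{equation}\label{afterM}
\begin{gathered}
K^2\mathcal R(\theta)+F-Q_h(w,U)=O_{X^{(M)}}(\beta_*^2),\qquad h+\nabla^2w=O_{X^{(M)}}(\beta_*),\\
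\text{where}\quad\beta_*=K^{2L+1}\beta^{JM}.
\end{gathered}
\end{equation}

\smallskip
{\it Step 2.- Return to the original frame.} By \eqref{newframe}, the forms $\theta^{(m)}_1,\dots,\theta^{(m)}_k$ are combinations of $\theta_1,\dots,\theta_k$. We claim that the coefficients are
$$O_{X^{(m)}}(K^{5Lm+(3m+1)J})\ \text{ for }\theta_1^{(m)},\qquad O_{X^{(m)}}(K^{5Lm+3mJ})\ \text{ for }\theta_2^{(m)},\dots,\theta_k^{(m)}.$$
This is clear for $m=0$, and it follows by induction from \eqref{newframe}. Indeed, the new first form is a combination of the old forms $2,\dots,k$ with coefficients $O(K^{5L+4J})$. The new second form is $K^{5L+2J}$ times the old first one, and the others are multiplied by $K^{5L+3J}$. For $i>k$ we have $\theta_i^{(M)}=K^{(5L+2J)M}\theta_i$.

Now put $K_*=K^{(J+5L)(M+1)}$, and let $X'$ be the frame of Definition \ref{Pk} for the parameter $K_*$. The bounds above say that $X'$ refines $X^{(M)}$, so \eqref{afterM} holds in the frame $X'$. The coefficients of $K^2\mathcal R(\theta)$ lie in $(0,K_*]$ and do not depend on the data, and $w,U=O_{X'}(K_*)$. Finally,
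$$\frac{\log\beta_*}{\log K_*}=-\frac{(4-\ep)JM-2L-1}{(J+5L)(M+1)}\le-4+2\ep$$
if $J$ and $M$ are fixed large enough. This is $(P_k)$ for the parameter $K_*$, with $2\ep$ in place of $\ep$.
\end{proof}

We shall use only the case in which $k=d$ and $X$ is the standard frame.

\begin{corollary}\label{stage}
Let $\ep\in(0,1)$ and a sequence $(C_m)_{m\ge0}$ be given. There is a constant $C$ such that, for every large $K$, there are a constant positive definite matrix $D$ and a number $C_K$ with the following property. If $\|h\|_{C^m(\R^d)}+\|F\|_{C^m(\R^d)}\le C_m$ for all $m$, then there are smooth $w,U$ with $\|w\|_{C^2}+\|U\|_{C^2}\le C_K$ and
$$|D+F-Q_h(w,U)|\le CK^{-2+2\ep},\qquad|\nabla^2w|\le CK^{2+\ep}.$$
\end{corollary}

\begin{proof}
Apply $(P_d)$ to the family of all such pairs $(h,F)$.
\end{proof}

\section{Existence results for the two systems}\label{exist}

The exponents in Corollary \ref{stage} do not depend on $d$. Hence we can treat a manifold by embedding it in some $\R^d$ and solving the model problem there.

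\begin{theorem}\label{main}
Let $\Sigma$ be a compact orientable smooth manifold of dimension $n\ge2$, with or without boundary. Let $g$ be a Riemannian metric of class $C^{0,\mu}$, $0<\mu\le1$, and let
$$0<\alpha<\min\{1/3,\ \mu/2\}.$$
Then every short $C^1$ immersion $\underline u:\Sigma\to\R^{n+1}$ is a uniform limit of isometric immersions of class $C^{1,\alpha}$. If $\underline u$ is an embedding, they can be chosen to be embeddings.
\end{theorem}

\begin{proof}
After a small contraction and a smoothing, we may assume that $\underline u$ is smooth and strictly short. We extend $g$ and $\underline u$, with the same properties, to a compact orientable manifold $\Sigma'$ which contains $\Sigma$ in its interior. If $\Sigma$ is closed we take $\Sigma'=\Sigma$. We embed $\Sigma'$ in some $\R^d$, and we denote by $\pi$ the nearest point projection onto $\Sigma'$, which is smooth near $\Sigma$.

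In this proof $C$ and $C_m$ depend only on $\Sigma'\subset\R^d$, $g$ and the exponents, while $C_K$ may also depend on $K$.

\smallskip
{\it Step 1.- Parameters and first approximation.} Fix $\alpha'$ with $\alpha<\alpha'<\min\{1/3,\mu/2\}$, and put
$$\vartheta=K^{-2+3\ep},\qquad\Lambda=\vartheta^{-(1-\alpha')/(2\alpha')}.$$
Since $\alpha'<1/3$, we can fix $\ep$ so small that $\Lambda\ge K^{2+2\ep}$. Define
$$\delta_q=\delta_0\vartheta^q,\qquad M_q=M_0\Lambda^q,\qquad\ell_q=\delta_q^{1/2}/M_q=\ell_0\,\vartheta^{q/(2\alpha')}.$$
We choose first $K$ large, then $\delta_0$ small, and last $M_0$ large. Let $D_*=D/(1-\vartheta)$, with $D$ from Corollary \ref{stage}, and let $g_q=g-\delta_qD_*|_{T\Sigma'}$.

Let $\Sigma_q$ be the set of points of $\Sigma'$ at Euclidean distance less than $s_q$ from $\Sigma$, where $s_0$ is a small constant and $s_{q+1}=s_q-6\ell_q$. For large $M_0$ we have $s_q\ge s_0/2$. We shall construct smooth maps $u_q:\Sigma_q\to\R^{n+1}$ with
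\begin{equation}\label{ind}
|g_q-u_q^*e|\le\delta_q,\qquad|\nabla^2u_q|\le M_q.
\end{equation}
For small $\delta_0$ this implies $g/2\le u_q^*e\le2g$.

For small $\delta_0$, the map $\underline u$ is also strictly short for $g_0$. By the $C^1$ theorem of Nash and Kuiper \cite{Nash,Kuiper} and a smoothing, there is a smooth immersion $u_0$ of $\Sigma'$, uniformly as close to $\underline u$ as we wish, with $|g_0-u_0^*e|\le\delta_0$. It is an embedding if $\underline u$ is. The second bound in \eqref{ind} holds for $q=0$ if $M_0$ is large.

\smallskip
{\it Step 2.- Mollification.} Assume \eqref{ind}, and write $\delta,M,\ell$ for $\delta_q,M_q,\ell_q$. Let $\bar u$ and $\bar g$ be the mollifications in $\R^d$, at scale $\ell$, of $u_q\circ\pi$ and $\pi^*g_q$. They are defined at the points within distance $2\ell$ of $\Sigma_{q+1}$. There we have
$$|d\bar u-d(u_q\circ\pi)|\le C\delta^{1/2},\qquad|\nabla^{m+2}\bar u|\le C_mM\ell^{-m}.$$
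We use the commutator estimate of \cite{CDS}: for a standard mollifier $\varphi_\ell$,
$$\big|\nabla^m\big((ff')*\varphi_\ell-(f*\varphi_\ell)(f'*\varphi_\ell)\big)\big|\le C_m\ell^{2-m}\|\nabla f\|_\infty\|\nabla f'\|_\infty.$$
Together with \eqref{ind} and $\ell M=\delta^{1/2}$, it gives $|\nabla^m(\bar g-\bar u^*e)|\le C_m\delta\ell^{-m}$.

The restriction of $d\bar u(x)$ to $T_{\pi(x)}\Sigma'$ is injective, with uniform bounds. Let $\nu(x)$ be the unit normal to its image which is determined by the orientation. For a covector $\eta$ of $\R^d$, let $\mathcal T(x)\eta$ be the vector in that image such that
$$d\bar u(\xi)\cdot\mathcal T\eta=\eta(\xi)\qquad\text{for all }\xi\in T_{\pi(x)}\Sigma'.$$
Both $\nu$ and $\mathcal T$ are smooth functions of $(x,d\bar u(x))$. They are therefore bounded, and $|\nabla^m\nu|+|\nabla^m\mathcal T|\le C_mM\ell^{1-m}$ for $m\ge1$. Consequently the matrix fields
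$$F(y)=\delta^{-1}(\bar g-\bar u^*e)(\ell y),\qquad h(y)=-M^{-1}\sym(d\bar u\cdot d\nu)(\ell y)$$
have derivatives of all orders bounded independently of $q,K,\delta_0,M_0$. We multiply them by a cutoff function equal to one on $\ell^{-1}\Sigma_{q+1}$. Then Corollary \ref{stage} gives $w$ and $U$.

\smallskip
{\it Step 3.- The perturbation.} On $\Sigma_{q+1}$ define
$$u_{q+1}(x)=\bar u(x)+\ell\delta^{1/2}w(x/\ell)\,\nu(x)+\ell\delta\,\mathcal T(x)U(x/\ell).$$
For a unit tangent vector $\xi$, with $w,U$ and their derivatives evaluated at $x/\ell$,
$$du_{q+1}(\xi)=d\bar u(\xi)+\delta^{1/2}dw(\xi)\,\nu+\ell\delta^{1/2}w\,d\nu(\xi)+\delta\,\mathcal T\nabla_\xi U+O(C_K\delta^{3/2}).$$
The third and fourth terms are $O(C_K\delta)$, and $d\bar u(\xi)\cdot\nu=0$. Taking squares we find, on tangent vectors,
$$u_{q+1}^*e=\bar u^*e+\delta\,Q_h(w,U)+O(C_K\delta^{3/2}).$$
Since $g_{q+1}=g_q+\delta D$, it follows that
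$$g_{q+1}-u_{q+1}^*e=(g_q-\bar g)+\delta\big(D+F-Q_h(w,U)\big)+O(C_K\delta^{3/2}).$$
As $\mu>2\alpha'$, we have $|g_q-\bar g|\le C_K\ell_q^\mu\le C_K\ell_0^\mu\vartheta^q$. Thus
$$|g_{q+1}-u_{q+1}^*e|\le\big(CK^{-2+2\ep}+C_K\delta_0^{1/2}+C_K\ell_0^\mu/\delta_0\big)\delta_q\le\delta_{q+1},$$
by the order in which the parameters are chosen. In the same way,
$$|\nabla^2u_{q+1}|\le\big(C+CK^{2+\ep}+C_K\delta_0^{1/2}\big)M_q\le M_{q+1}.$$
This proves \eqref{ind} for $q+1$.

\smallskip
{\it Step 4.- Convergence.} The difference $u_{q+1}-u_q$ is bounded by $C_K\ell_q$ in $C^0$, by $C_K\delta_q^{1/2}$ in $C^1$ and by $C_KM_q$ in $C^2$. By interpolation,
$$\|u_{q+1}-u_q\|_{C^{1,\alpha}}\le C_K\delta_0^{(1-\alpha)/2}M_0^\alpha\,\vartheta^{q(1-\alpha/\alpha')/2},$$
which is summable. The limit $u\in C^{1,\alpha}$ satisfies $u^*e=g$. Moreover $|u-u_0|\le C_K\ell_0$ and $|du-du_0|\le C_K\delta_0^{1/2}$ on a fixed neighborhood of $\Sigma$ in $\Sigma'$.

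Suppose finally that $u_0$ is an embedding. For small $\delta_0$, the bound on $du-du_0$ and the inequality $u_0^*e\ge g/2$ show that $u$ separates points closer than some distance which does not depend on $M_0$. The bound on $u-u_0$ shows that it separates all other pairs when $M_0$ is large.
\end{proof}

\begin{theorem}\label{thMA}
Let $\Omega\subset\R^n$ be a bounded smooth domain, let $H\in C^{0,\mu}(\overline\Omega)$ be a symmetric matrix field, and let $0<\alpha<\min\{1/3,\mu/2\}$. Let $(\underline v,\underline z)\in C^1(\overline\Omega)$ be such that $H-(d\underline v)^2-\E\underline z$ is positive definite on $\overline\Omega$. Then $(\underline v,\underline z)$ is a uniform limit of solutions of \eqref{MA} of class $C^{1,\alpha}(\overline\Omega)$.
\end{theorem}

\begin{proof}
We follow the previous proof with $d=n$, $u=(v,z)$, $g=H$, and $(dv)^2+\E z$ in place of $u^*e$. We may assume that $(\underline v,\underline z)$ is smooth, and that the hypotheses hold on a slightly larger domain. Only two points change.

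The first one is the initial approximation. By Nash's decomposition lemma \cite{Nash}, on a compact set of positive definite matrices we can write $P=\sum a_i(P)^2\xi_i^2$, with finitely many fixed covectors $\xi_i$ and smooth functions $a_i$. We apply this to a smooth field within $\delta_0/2$ of $H-\delta_0D_*-(d\underline v)^2-\E\underline z$. For smooth $h$ and $a$, the pair
$$w=\frac{\sqrt2\,a}\lambda\sin(\lambda\xi\cdot x),\qquad U=-\frac{a^2}{4\lambda}\sin(2\lambda\xi\cdot x)\,\xi$$
satisfies $Q_h(w,U)=a^2\xi^2+O(\lambda^{-1})$. We add these pairs one after another by \eqref{comp}, each with a sufficiently large $\lambda$. This gives $(v_0,z_0)$, uniformly close to $(\underline v,\underline z)$, which satisfies \eqref{ind}. The bound on $|dv_0|$ is independent of $K$ and $\delta_0$. For small $\delta_0$ such a bound persists along the iteration, since the increments are at most $C_K\delta_q^{1/2}$.

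The second one is the perturbation. We take $h(y)=M^{-1}\nabla^2\bar v(\ell y)$ and
$$v_{q+1}=\bar v+\ell\delta^{1/2}w(x/\ell),\qquad z_{q+1}=\bar z+\ell\delta\,U(x/\ell)-\ell\delta^{1/2}w(x/\ell)\,d\bar v.$$
By \eqref{host}, this changes $(d\bar v)^2+\E\bar z$ by exactly $\delta Q_h(w,U)$. All the estimates are the same as before.
\end{proof}

For a symmetric matrix field $H$ put
$$\mathcal L(H)=\sum_{i<j}\big(\partial_i\partial_jH_{ij}-\tfrac12\partial_i^2H_{jj}-\tfrac12\partial_j^2H_{ii}\big).$$
By \eqref{det}, $\mathcal L((dv)^2)=\sigma_2(D^2v)$ for smooth $v$, where $\sigma_2$ is the sum of the principal minors of order two. A function $v\in C^1$ is a {\it very weak solution} of $\sigma_2(D^2v)=f$ if $\mathcal L((dv)^2)=f$ in the sense of distributions.

\begin{corollary}
Let $\Omega\subset\R^n$ be a bounded smooth domain, $n\ge2$, and let $f\in L^p(\Omega)$ with $p\ge3n/4$. For every $\alpha<1/3$, the very weak solutions of $\sigma_2(D^2v)=f$ of class $C^{1,\alpha}(\overline\Omega)$ are dense in $C(\overline\Omega)$.
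\end{corollary}

\begin{proof}
Solve $-\frac{n-1}2\Delta\psi=f$ with $\psi\in W^{2,3n/4}(\Omega)\subset C^{0,2/3}(\overline\Omega)$. Then $\mathcal L(\psi I)=f$, and $\mathcal L(\E z)=0$ for every $z$. Apply Theorem \ref{thMA} with $H=\psi I$, any smooth $\underline v$, and $\underline z=-cx$ with $c$ large.
\end{proof}

For $n=2$ this corollary is the theorem of \cite{CHI1}.

\section{Final comments and open questions}\label{final}

\subsection{The exponent}
In Step 3 of Lemma \ref{phase}, the frequency in the first direction grows by $K^2$ at each step, while the defect on $Z$ decreases by $K^{-2+2\ep}$. The delay works because the first rate is at least as fast as the second. This balance allows us to add two dimensions without loss, and it leaves no margin at $\ep=0$. We make no claim about $\alpha\ge1/3$.

\subsection{Nonorientable manifolds}
Orientability is used only to choose the normal $\nu$. For a one-sided immersion, $w$ would have to be a section of the normal line bundle. It would be enough to have a version of Corollary \ref{stage} which is equivariant under an involution that changes the signs of $w$ and $h$. We have not proved this version.

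\subsection{Boundary conditions}
Our solutions are free on the boundary. It would be interesting to know if the same range of exponents can be reached, in every dimension, with prescribed boundary values for $u$ or for $v$.

\end{document}
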